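\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\newtheorem{cons}[prop]{Construction}
\newtheorem{hyp}[prop]{Hypothesis}

\newcommand{\ff}{\mathbb F}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\DEC}{\mathrm{DEC}}
\newcommand{\eps}{\varepsilon}

\title{Codes that have an error-correcting pair\\ are hard to recognize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

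\begin{abstract}
A McEliece cryptosystem with an algebraic decoder rests on two assumptions:
random codes are hard to decode, and the public code cannot be told from a
random one. Our main result is that for random subcodes of binary Goppa codes
the first assumption implies the second. This holds for length $n$, degree $t$
and redundancy $r\geq t^2n^{1/2+\delta}$, even if the Goppa polynomial is
public. The exponent $1/2$ is optimal, since the square code distinguisher
succeeds when $2r^2\leq n$. We also prove two worst-case results. It is
NP-hard, under randomized reductions, to tell subcodes of Goppa codes that
correct $n^{1-\delta}$ errors from codes that have no $2$-error-correcting pair
over any extension field. Deciding whether a binary code is an irreducible
Goppa code is NP-complete.
\end{abstract}

\section{Introduction}

The notion of an error-correcting pair (ECP) is due to Pellikaan \cite{Pe} and
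K\"otter \cite{Ko}. It isolates what the classical decoders of Reed-Solomon,
Goppa and algebraic geometry codes have in common. M\'arquez-Corbella and
Pellikaan \cite{MP15} asked which codes have such a pair. They proved that an
$[n,n-2t,2t+1]$ code has a $t$-ECP only if it is a generalized Reed-Solomon
code, so in that case a pair is found efficiently by \cite{SS}. In \cite{MP12}
they proposed the codes with a $t$-ECP as keys for the cryptosystems of McEliece
and Niederreiter \cite{Mc,Ni}, and asked whether in general it is hard to
recognize these codes and to retrieve a pair.

The hardness of recognizing the keys has been a separate assumption in such
systems, and it has often failed. It fails for generalized Reed-Solomon codes
\cite{SS}, for many of the subcodes proposed by Berger and Loidreau
\cite{BL,Wi10}, and for Goppa codes of high rate \cite{FGOPT}. For Goppa codes
of constant rate, the distinguishers of \cite{Ra,HW} were followed by one that
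runs in quasipolynomial time \cite{GIJS}. Alekhnovich \cite{Al} avoids the
assumption by using sparse vectors as the trapdoor, see also \cite{KMP}. We know
of no earlier reduction from decoding random codes to recognizing random
subcodes of a Goppa or Reed-Solomon code. The purpose of this paper is to give
one.

Section \ref{s:goppa} recalls the facts on error-correcting pairs and Goppa
codes that we need. Section \ref{s:random} states the decoding problem, defines
the keys, and shows that they are recognized when the redundancy is below
$\sqrt{n/2}$.

Section \ref{s:main} contains the main result: every algorithm that recognizes
random subcodes of Goppa codes can be turned into a decoder for uniformly random
errors in uniformly random linear codes. We obtain a cryptosystem with a Goppa
trapdoor whose security depends on the decoding problem alone.

The last two results concern the worst case. Section \ref{s:gap} shows that the
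largest $t$ for which a code has a $t$-ECP is hard to approximate within a
factor $n^{1-\delta}$. Section \ref{s:exact} shows that the worst-case form of
the Goppa code distinguishing problem of \cite{CFS} is NP-complete. The closest
earlier hardness results that we know \cite{Wi06} compare two codes that are
both part of the input.

\subsection{Notation}

We write $q=2^m$, and $K$ is the algebraic closure of $\ff_2$. The dimension and
the minimum distance of a linear code $C$ are $k(C)$ and $d(C)$. The span of the
coordinatewise products $\ba*\bb$ with $\ba\in A$ and $\bb\in B$ is $A*B$.
Random choices are uniform and independent unless we say otherwise. An algorithm
\emph{distinguishes} two distributions with \emph{advantage} $\eps$ if its
probabilities of accepting them differ by at least $\eps$.

\section{Error-correcting pairs and Goppa codes}
\label{s:goppa}

\begin{defi}
Let $C$ be a binary linear code of length $n$. Two linear codes $A$ and $B$ of
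length $n$ over a finite extension of $\ff_2$ form a \emph{$t$-ECP} for $C$ if
\[
(A*B)\perp C,\qquad k(A)>t,\qquad d(B^\perp)>t,\qquad d(A)+d(C)>n .
\]
\end{defi}

Given such a pair, one corrects $t$ errors with $O(n^3)$ field operations
\cite{Pe}. A $t$-ECP is also a $t'$-ECP for all $t'\leq t$.

Let $g\in\ff_q[X]$ be irreducible of degree $t\geq 2$, let $\beta\in\ff_{q^t}$
be a root of $g$, and put $\rho=mt$. We identify $\ff_{q^t}$ with $\ff_2^\rho$
and define
\[
h:\ff_q\longrightarrow\ff_2^\rho,\qquad h(x)=\frac{1}{x+\beta}.
\]
A \emph{support} is an $n$-tuple $\bx$ of distinct elements of $\ff_q$, called
\emph{locators}. Let $H(\bx)$ be the $\rho\times n$ matrix with columns
$h(x_i)$. The \emph{irreducible Goppa code} $\Gamma(\bx,g)$ is the binary code
with parity check matrix $H(\bx)$.

\begin{ex}\label{ex:ecp}
The code $\Gamma(\bx,g)$ is orthogonal to the words $(f(x_i)/g(x_i)^2)_i$ with
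$\deg f<2t$, and its minimum distance is at least $2t+1$, see \cite[Ch.~12]{MS}.
Hence
\[
A=\{(f(x_i)/g(x_i)^2)_i \mid \deg f\leq t\},\qquad
B=\{(f(x_i))_i\mid \deg f<t\}
\]
is a $t$-ECP for every nonzero subcode of $\Gamma(\bx,g)$.
\end{ex}

\begin{lemma}\label{l:weil}
Let $\phi$ be a nonzero linear form on $\ff_2^\rho$. Then
\[
\Big|\sum_{x\in\ff_q}(-1)^{\phi(h(x))}\Big|\leq (2t-2)\sqrt q+1 .
\]
If $q\geq 256t^2$, then $\phi\circ h$ takes each value at most $9q/16$ times.
\end{lemma}

\begin{proof}
We have $\phi(h(x))=\mathrm{Tr}_{\ff_q/\ff_2}(f(x)/g(x))$ for a nonzero
$f\in\ff_q[X]$ of degree less than $t$. The function $f/g$ has $t$ poles, all
simple. So the inequality is the Weil bound for rational functions \cite{MM}.
Its right side is at most $q/8$ when $q\geq 256t^2$.
\end{proof}

\section{Random codes and random subcodes}
\label{s:random}

\begin{defi}
In the \emph{decoding problem} $\DEC(N,k,w)$ one is given a random binary
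$k\times N$ matrix $G$ and the word $\by=\bs G+\be$. Here $\bs\in\ff_2^k$ is
random and $\be$ is a random word of weight $w$. The task is to find a codeword
at distance $w$ from $\by$.
\end{defi}

When the rate is fixed and $w=o(N)$, the known refinements of information set
decoding all have the same exponent \cite{CS}, which is at least a constant
times $wk/N$. The following is a usual form of the assumption that random codes
are hard to decode. It is the fixed-weight version of learning parity with
polynomially small noise. We use it only in Corollary \ref{c:main}.

\begin{hyp}\label{h:dec}
Let $\delta>0$. If $w^2\leq N-k$ and $wk\geq N^{1+\delta}$, then circuits of
size polynomial in $N$ solve $\DEC(N,k,w)$ only with probability
$N^{-\omega(1)}$.
\end{hyp}

\begin{prop}[Goldreich-Levin]\label{p:gl}
Let $\bs\in\ff_2^k$. Suppose that a probabilistic procedure, given a random
$\ba\in\ff_2^k$, returns $\ba\cdot\bs$ with probability at least $1/2+\gamma$.
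Then a number of operations and calls that is polynomial in $k/\gamma$ suffices
to compute a list that contains $\bs$ with probability at least $1/2$.
\end{prop}

\begin{proof}
See \cite{GL}.
\end{proof}

The idea of hiding a code by publishing a random subcode is that of \cite{BL}.

\begin{defi}
Let $\rho\leq r<n\leq q$. A \emph{key} of type $(n,r,g)$ is the random matrix
\[
P=S\begin{pmatrix}H(\bx)\\ R\end{pmatrix},
\]
where $\bx$ is a random support, $R$ is a random binary $(r-\rho)\times n$
matrix and $S$ is a random invertible binary $r\times r$ matrix.
\end{defi}

So $P$ is a parity check matrix of a random subcode of $\Gamma(\bx,g)$. In the
Niederreiter system a word $\be$ of weight $t$ is encrypted as $P\be^T$. Whoever
knows $\bx$ and $g$ decrypts without failures, by Example \ref{ex:ecp}.

Some redundancy is needed to hide the structure. The next result is a simple
form of the square code distinguisher of \cite{FGOPT,MP12}.

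\begin{prop}\label{p:square}
If $2r^2\leq n$, then a key is distinguished from a random $r\times n$ matrix in
polynomial time, with advantage $1-2^{-\Omega(n)}$.
\end{prop}

\begin{proof}
Every $u=h(x)$ satisfies $u+u^q+(\beta+\beta^q)u^{q+1}=0$. This polynomial has
degree less than $q^t$, so it does not vanish on all of $\ff_{q^t}$. One of its
binary coordinates is therefore a nonzero Boolean function of degree at most $2$
without constant term. Composing with a surjective linear map, we get such a
function on $\ff_2^r$ that vanishes on all columns of the key. Its existence is
tested by linear algebra. A nonzero function of degree at most $2$ vanishes at a
random point with probability at most $3/4$. So a random matrix passes the test
with probability at most $2^{r(r+1)/2}(3/4)^n\leq(2^{1/3}\cdot 3/4)^n$.
\end{proof}

\section{Main Theorem}
\label{s:main}

In this section we assume that $q\geq\max\{4n,256t^2\}$, $2\rho\leq r<n$ and
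$0<\eps\leq1$. We put
\begin{equation}\label{e:par}
L=3\lceil \rho+\log_2(12n/\eps)\rceil,\quad N=nL,\quad
k=\lfloor r/\rho\rfloor-1,\quad w=\lfloor\sqrt n\rfloor .
\end{equation}

The idea is to give every position $L$ spare locators, and to read an error
vector as an instruction to exchange $w$ locators for spare ones. The result is
again a Goppa code, and its parity check matrix is an affine function of the
error vector. The generator matrix of the code to be decoded supplies the random
parity checks.

\begin{cons}\label{c:red}
Index the coordinates of $\ff_2^N$ by the pairs $(i,l)$ with $1\leq i\leq n$ and
$1\leq l\leq L$. Choose a random support $\bx$. For each pair choose a random
\emph{spare locator} $x_{il}\in\ff_q\setminus\{x_1,\ldots,x_n\}$. Define a
linear map $\Phi:\ff_2^N\to\ff_2^{\rho\times n}$ by letting the $i$-th column of
$\Phi(\bu)$ be
\[
\sum_{l=1}^L u_{il}\big(h(x_{il})+h(x_i)\big).
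\]
Let $G$ be a $k\times N$ matrix with rows $\bg_1,\ldots,\bg_k$, and let
$\by\in\ff_2^N$. Define
\[
P(G,\by)=S\begin{pmatrix}
H(\bx)+\Phi(\by)\\ \Phi(\bg_1)\\ \vdots\\ \Phi(\bg_k)\\ R_0
\end{pmatrix},
\]
where $R_0$ consists of $r-(k+1)\rho$ random rows and $S$ is a random invertible
matrix.
\end{cons}

Let $\be\in\ff_2^N$ be a random word of weight $w$. Let $E$ be the event that
the $w$ pairs $(i,l)$ with $e_{il}=1$ have distinct indices $i$ and distinct
spare locators $x_{il}$. If $E$ occurs, let $\bx'$ be obtained from $\bx$ by
replacing $x_i$ with $x_{il}$ for these pairs. Then $\bx'$ is a support, and
\begin{equation}\label{e:swap}
H(\bx)+\Phi(\be)=H(\bx').
\end{equation}

\begin{lemma}\label{l:event}
The event $E$ has probability at least $1/3$. Conditioned on $E$, the support
$\bx'$ is uniformly distributed, and $\Phi$ is surjective with probability at
least $1-\eps/4$.
\end{lemma}

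\begin{proof}
Two distinct random pairs have the same index $i$ with probability at most
$1/n$. They have the same spare locator with probability $1/(q-n)\leq1/(3n)$.
So $E$ fails with probability at most $\binom w2\cdot\frac4{3n}\leq\frac23$.

The joint distribution of the locators and the event $E$ are invariant under all
permutations of the set $\ff_q$. These permutations act transitively on the
supports. Hence $\bx'$ is uniform.

Suppose that $\Phi$ is not surjective. Then there are an index $i$ and a nonzero
linear form $\phi$ with $\phi(h(x_{il}))=\phi(h(x_i))$ for all $l$. Fix $\bx$,
$i$ and $\phi$. These $L$ events are independent, and each has probability at
most $(9q/16)/(q-n)\leq3/4$ by Lemma \ref{l:weil}. So $\Phi$ fails to be
surjective with probability at most
\[
n2^\rho(3/4)^L\leq n2^{\rho-L/3}\leq\eps/12 .
\]
Conditioning on $E$ multiplies this bound by at most $3$.
\end{proof}

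\begin{lemma}\label{l:dist}
Condition on $E$. Let $G$ be a random matrix and let $\bs\in\ff_2^k$ be fixed.
\begin{enumerate}
\item If $\by=\bs G+\be$, then $P(G,\by)$ is within statistical distance
$\eps/4$ of a key.
\item If $\by$ is a random word, then $P(G,\by)$ is within statistical distance
$\eps/4$ of a random matrix.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the matrix formed by $\Phi(\bg_1),\ldots,\Phi(\bg_k)$ and $R_0$.

In the first case the top block equals $H(\bx')+\sum_js_j\Phi(\bg_j)$ by
\eqref{e:swap}. Row operations that depend only on $\bs$ remove the sum, and
they are absorbed by the random matrix $S$. So $P(G,\by)$ has the distribution
of $S\binom{H(\bx')}{R}$. For every choice of $\be$ and of the locators such
that $\Phi$ is surjective, the matrix $R$ is uniform. Replace $R$ by a fresh
random matrix whenever $\Phi$ is not surjective. By Lemma \ref{l:event}, this
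changes the distribution by at most $\eps/4$ and gives exactly a key.

In the second case $\Phi(\by)$ and $R$ are uniform and independent whenever
$\Phi$ is surjective.
\end{proof}

It remains to pass from distinguishing to decoding. For this we apply
Proposition \ref{p:gl} in the manner of \cite{FS,AIK}.

\begin{thm}\label{t:main}
Let $g\in\ff_q[X]$ be any irreducible polynomial of degree $t\geq2$. Let
$q\geq\max\{4n,256t^2\}$ and $2mt\leq r<n$. Suppose that an algorithm
$\mathcal D$ distinguishes keys of type $(n,r,g)$ from random $r\times n$
matrices with advantage $\eps$. Then $\DEC(N,k,w)$, with the parameters
\eqref{e:par}, is solved with probability at least $\eps/24$ by a number of
operations and calls to $\mathcal D$ that is polynomial in $n/\eps$.
\end{thm}

\begin{proof}
We may assume that $\mathcal D$ accepts keys more often than random matrices,
since we can also try its negation. Let $G$ and $\by=\bs G+\be$ be given. The
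candidate $\bs=0$ is tested directly, so fix $\bs\neq0$.

Choose the locators of Construction \ref{c:red} once and for all. Consider the
following procedure with input $\ba\in\ff_2^k$. Choose a random word
$\bu\in\ff_2^N$ and put $G'=G+\ba^T\bu$. Run $\mathcal D$ on $P(G',\by)$, with
fresh $S$ and $R_0$. Return $0$ if it accepts and $1$ otherwise.

Condition on $E$, which involves only $\be$ and the locators. For each $\ba$,
the pair $(G',\bu)$ is uniform and independent of these data, and
\[
\by=\bs G'+\be+(\ba\cdot\bs)\bu .
\]
So we are in the first case of Lemma \ref{l:dist} if $\ba\cdot\bs=0$, and in the
second case if $\ba\cdot\bs=1$. The probability of acceptance in the first case
exceeds that in the second by at least $\eps/2$. For random $\ba$ the two cases
are equally likely. Hence the procedure returns $\ba\cdot\bs$ with probability
at least $1/2+\eps/4$.

Call a choice of $G$, $\be$ and the locators \emph{good} if, with this choice
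fixed, the procedure is correct with probability at least $1/2+\eps/8$. Let $p$
be the probability of a good choice, given $E$. Then $\eps/4\leq\eps/8+p/2$, so
$p\geq\eps/4$. For a good choice, Proposition \ref{p:gl} gives a list that
contains $\bs$ with probability at least $1/2$. We test for every $\bs'$ in the
list whether $\by+\bs'G$ has weight $w$. The algorithm does not need to know
whether $E$ occurred, and it succeeds with probability at least
$\frac13\cdot\frac\eps4\cdot\frac12$.
\end{proof}

\begin{cor}\label{c:main}
Assume Hypothesis \ref{h:dec} and fix $\delta>0$. Let $4n\leq q\leq n^{O(1)}$,
$t\geq 2$ and
\[
t^2n^{1/2+\delta}\leq r\leq n/2 .
\]
Then the following holds for all circuits of size polynomial in $n$.
\begin{enumerate}
\item They distinguish a key of type $(n,r,g)$ from a random matrix only with
advantage $n^{-\omega(1)}$.
\item Let moreover $t\geq n^\delta$. They recover a random word $\be$ of weight
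$t$ from a key $P$ and $P\be^T$ only with probability $n^{-\omega(1)}$. The same
bound holds for finding any $t$-ECP for the code with parity check matrix $P$.
\end{enumerate}
\end{cor}

\begin{proof}
The conditions of Theorem \ref{t:main} hold for large $n$. Let $\eps=n^{-c}$ for
a constant $c$. Then $\rho$ and $L$ are $O(t\log n)$, so $N\leq n^2$ and
\[
\frac{wk}{N}=\Omega\Big(\frac{r}{t^2\sqrt n\log^2n}\Big)\geq N^{\delta/3}.
\]
Also $w^2\leq n\leq N-k$. So advantage $\eps$ contradicts Hypothesis
\ref{h:dec}.

Suppose that a circuit recovers $\be$ with probability $n^{-c}$. Its success can
be tested by choosing $\be$ oneself. By the first part it therefore succeeds
with probability at least $n^{-c}/2$ when $P$ is a random matrix. Given an
instance $(G,\by)$ of $\DEC(n,n-r,t)$, choose a random parity check matrix $P$
for $G$. Apart from rank defects, which have exponentially small probability,
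$P$ is a random matrix and $P\by^T=P\be^T$. So the instance is solved. This
contradicts Hypothesis \ref{h:dec}, since $t^2\leq r$ and
$t(n-r)\geq n^{1+\delta}/2$. Finally, any $t$-ECP recovers $\be$ in polynomial
time.
\end{proof}

\begin{rem}
For $t=n^{o(1)}$, Proposition \ref{p:square} and Corollary \ref{c:main} place
the threshold for efficient recognition at redundancy $n^{1/2+o(1)}$. So for
these keys the square code distinguisher has essentially the largest possible
range. At rate $1/2$ the corollary allows $t=n^{1/4-\delta}$.
\end{rem}

\begin{rem}
The polynomial $g$ may be known to $\mathcal D$. If it is chosen at random, the
proof is the same, with $g$ drawn together with the locators. The only property
of $h$ that was used is the second statement of Lemma \ref{l:weil}. So the
theorem holds for every efficiently computable set of at least $4n$ parity check
columns with that property.
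\end{rem}

\section{Error-correcting pairs in the worst case}
\label{s:gap}

In this section $q\geq256t^2$. To a triple $(x_1,x_2,x_3)\in\ff_q^3$ we attach
the point $(h(x_1),h(x_2),h(x_3))$ of $(K^\rho)^3$. A quadratic form on this
space is \emph{mixed} if it contains a product of variables from two different
factors. A family of triples is \emph{separating} if no mixed form
$f_1f_2+f_3f_4$, with the $f_j$ linear over $K$, vanishes at all its points.

\begin{lemma}\label{l:mixed}
A mixed quadratic form $Q$ is nonzero at the point of a random triple with
probability at least $1/20$.
\end{lemma}

\begin{proof}
Say that the bilinear part $b$ of $Q$ between the first two factors is nonzero.
Take random $x_1,x_1',x_2,x_2',x_3$. The values of $Q$ at the four triples of
$\{x_1,x_1'\}\times\{x_2,x_2'\}\times\{x_3\}$ add up to
\[
b\big(h(x_1)+h(x_1'),\,h(x_2)+h(x_2')\big).
\]
A nonzero $K$-linear form has a nonzero binary coordinate on $\ff_2^\rho$. By
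Lemma \ref{l:weil} it is nonzero at $h(x)+h(x')$ with probability at least
$2\cdot\frac9{16}\cdot\frac7{16}=\frac{63}{128}$. Applying this to both
arguments, the sum is nonzero with probability at least $(63/128)^2>1/5$. Each
of the four triples is uniform, and the claim follows.
\end{proof}

\begin{lemma}\label{l:sep}
\begin{enumerate}
\item A family of $2400\rho$ random triples is separating with probability at
least $1-e^{-24\rho}$.
\item A separating family of at most $6\rho^2$ triples can be computed in time
polynomial in $q$. Its entries can be taken distinct and outside a given set
$T$, provided that $|T|+18\rho^2\leq q/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We use a sample compression argument, compare \cite{LW}. The quadruples
$(f_1,\ldots,f_4)$ form an affine space of dimension $M=12\rho$. The $\ell=200M$
triples impose quadratic equations $E_1,\ldots,E_\ell$ on it. Suppose that they
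have a common zero $p$ that defines a mixed form. Start with $Z_0=K^M$. As long
as some $E_i$ does not vanish on $Z_j$, take the least such $i$, and let
$Z_{j+1}$ be an irreducible component of $Z_j\cap\{E_i=0\}$ through $p$. The
indices increase and the dimension drops. So the process stops after $j\leq M$
steps, and then all the $E_i$ vanish on $Z_j$.

Fix the $j$ indices and their triples. By B\'ezout's theorem there are at most
$2^j$ possibilities for $Z_j$. On each of them fix a point that defines a mixed
form, if there is one. By Lemma \ref{l:mixed}, the other equations all vanish at
this point with probability at most $(19/20)^{\ell-j}$. So the family fails to
be separating with probability at most
\[
\sum_{j\leq M}\binom\ell j2^j\Big(\frac{19}{20}\Big)^{\ell-j}
\leq(400e)^Me^{-199M/20}\leq e^{-2M}.
\]

2. Consider the space of quadratic forms over $\ff_2$ that vanish at the points
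chosen so far. If it contains a mixed form, search for a triple with new and
distinct entries at which this form is nonzero, and add that triple. It exists
by Lemma \ref{l:mixed}, because at most a fraction $3/100+3/q<1/20$ of the
triples is excluded. The dimension of the space drops, so we stop after at most
$\binom{3\rho+1}2\leq6\rho^2$ steps. The points are binary, so the forms over
$K$ that vanish at them are spanned by those over $\ff_2$. Hence none of them is
mixed.
\end{proof}

\begin{thm}\label{t:gap}
Fix $\delta>0$. Let a binary code $C$ of length $n$ and rate at least $0.99$ be
given, with an irreducible polynomial $g$ of degree $t$ over a field of size
$q=n^{O(1)}$. Consider the problem of telling the following cases apart.
\begin{enumerate}
\item[(a)] $C\subseteq\Gamma(\bx,g)$ for some support $\bx$. In particular $C$
has a $t$-ECP.
\item[(b)] $C$ has no $2$-ECP over any extension of $\ff_2$.
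\end{enumerate}
This problem is NP-hard for every fixed $t\geq2$, and also for
$t\geq n^{1/2-\delta}$. It is NP-hard under randomized reductions for
$t\geq n^{1-\delta}$.
\end{thm}

\begin{proof}
We reduce from the following NP-complete problem \cite{Sc}. Given $\nu$ clauses,
each a set of three Boolean variables, decide whether some assignment makes
exactly one variable true in every clause.

Put $\ell=2400\rho^2$ for the deterministic reduction and $\ell=2400\rho$ for
the randomized one, and let $n=\nu\ell$. Let $m$ be the least integer for which
$2^m\geq300n^2$. Then $m=O(\log\nu t)$, so the lower bounds on $t$ are met by
taking $t$ a large fixed power of $\nu$. An irreducible $g$ is found in
polynomial time \cite{Sh}.

Give each clause $\gamma$ a block $I_\gamma$ of $\ell$ positions and a
separating family of triples $(x_{iy})_{y\in\gamma}$, $i\in I_\gamma$, such that
all $3n$ entries are distinct. This is done with the second part of Lemma
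\ref{l:sep}, adding further triples as needed. In the randomized case random
triples do it with probability at least $9/10$, by the first part. For a
variable $y$, let $H_y$ be the $\rho\times n$ matrix whose column
$i\in I_\gamma$ is $h(x_{iy})$ if $y\in\gamma$, and zero otherwise. Let $C$ be
the intersection of the kernels of the $H_y$. Its redundancy is at most
$3\nu\rho\leq n/800$.

If an assignment is a solution, then the sum of the $H_y$ over its true
variables is $H(\bx)$ for a support $\bx$. So (a) holds.

Conversely, let $(A,B)$ be a $2$-ECP for $C$, and extend the scalars to $K$.
Choose three independent words of $A$, and let $u_i\in K^3$ list their $i$-th
entries. Since $d(B^\perp)>2$ and $K$ is infinite, there are two words of $B$
whose entries give pairwise independent vectors $v_i\in K^2$. The columns of one
block have rank at most $3\rho$, so $d(C)\leq3\rho+1$. Hence a nonzero word of
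$A$ has at most $3\rho$ zeros, that is,
\begin{equation}\label{e:zeros}
\text{a nonzero linear form on $K^3$ vanishes at $u_i$ for at most $3\rho$
indices $i$.}
\end{equation}
Since $(A*B)\perp C$, there are linear maps $M_y:K^\rho\to K^3\otimes K^2$, one
for each variable, such that
\[
u_i\otimes v_i=\sum_{y\in\gamma}M_y(h(x_{iy}))\qquad
\text{for all $\gamma$ and $i\in I_\gamma$.}
\]
Declare $y$ true if $M_y\neq0$. Every clause contains a true variable, by
\eqref{e:zeros}.

Suppose that a clause $\gamma$ contains two. Let $\mathcal M$ be the image of
$M_y$ for one of them, and let $\mathcal M'$ be the sum of the images for the
other two variables of $\gamma$. Both spaces are nonzero. A linear form $\phi$
on $K^3$ sends $X\in K^3\otimes K^2$ to a vector $\phi(X)\in K^2$. For any two
such forms, the determinant $\phi(X)\wedge\psi(X)$ vanishes on the tensors of
rank at most one. Our family is separating, so
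\begin{equation}\label{e:polar}
\phi(X)\wedge\psi(X')+\phi(X')\wedge\psi(X)=0
\qquad\text{for all $X\in\mathcal M$ and $X'\in\mathcal M'$.}
\end{equation}

Assume first that there are $X\in\mathcal M$ and $X'\in\mathcal M'$ of rank two.
Take $\phi\neq0$ with $\phi(X)=0$. As $\psi(X)$ runs through $K^2$, equation
\eqref{e:polar} gives $\phi(\mathcal M')=0$. In particular $\phi(X')=0$, and in
the same way $\phi(\mathcal M)=0$. So $\phi(u_i)=0$ on all of $I_\gamma$, which
contradicts \eqref{e:zeros}.

So one of the two spaces, say $\mathcal M$, consists of tensors of rank at most
one. Then \eqref{e:polar} also holds for $X'\in\mathcal M$. Take a nonzero
$X=u\otimes v\in\mathcal M$, a form $\phi\neq0$ with $\phi(u)=0$, and a form
$\psi$ with $\psi(u)=1$. We get $\phi(u_i)\,v_i\wedge v=0$ for all
$i\in I_\gamma$. At most one $v_i$ is proportional to $v$, and again
\eqref{e:zeros} is contradicted.

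Hence the assignment is a solution. If there is no solution, then (b) holds.
\end{proof}

\section{Goppa codes in the worst case}
\label{s:exact}

So far we have dealt with subcodes. We now consider equality.

\begin{thm}\label{t:exact}
The following problem is NP-complete, already for $t=2$. Given a binary
$[n,n-mt]$ code, decide whether it is an irreducible Goppa code of degree $t$
over $\ff_{2^m}$.
\end{thm}

The proof builds a closed chain of rigid bodies, as in the hardness proofs for
linkages \cite{Sa}. The discrete choice made by a body is a Frobenius twist.

Let $U_s$ be the group of $(2^s+1)$-th roots of unity in $K$. It spans
$\ff_{4^s}$ over $\ff_2$, and it contains $\ff_4^*$ if $s$ is odd. For $t=2$ the
map $x\mapsto z=(x+\beta^q)/(x+\beta)$ is a bijection from $\ff_q$ to
$U_m\setminus\{1\}$, and $z+1=(\beta+\beta^q)h(x)$. So the irreducible Goppa
codes of degree two are the codes
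\begin{equation}\label{e:circle}
\Big\{\bc\in\ff_2^n \;\Big|\; \sum_ic_i(z_i+1)=0\Big\}
\quad\text{with distinct $z_i\in U_m\setminus\{1\}$.}
\end{equation}
A word of even weight in such a code satisfies $\sum c_iz_i=0$. Taking $q$-th
powers, it also satisfies $\sum c_iz_i^{-1}=0$.

\begin{lemma}\label{l:rigid}
Let $s\geq11$ and let $z:U_s\to K^*$ be injective. Suppose that
$\sum_{\xi\in T}z(\xi)=\sum_{\xi\in T}z(\xi)^{-1}=0$ for every subset $T$ of
$U_s$ of even size and sum zero. Then $z(\xi)=u\xi^{2^j}$ for some $u\in K^*$
and $j\in\mathbb Z/2s$.
\end{lemma}

\begin{proof}
By duality we can write $z=a+\sum_ja_j\xi^{2^j}$ and
$z^{-1}=b+\sum_jb_j\xi^{2^j}$, with $j\in\mathbb Z/2s$. Modulo $2^s+1$ the
exponents that occur are $0$ and $\pm2^i$ with $0\leq i<s$.

Let $j$ and $j'$ have cyclic distance at least $3$ modulo $s$. We claim that
$2^j+2^{j'}$ is not a sum of two such exponents in any other way. Indeed, a
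second representation gives a congruence that involves at most four values of
$i$. These miss two consecutive residues modulo $s$. After multiplying by a
power of $2$, all terms have absolute value at most $2^{s-3}$, so the congruence
is an equality of integers. The odd part of its left side is $\pm(2^d\pm1)$ with
$d\geq3$, and this determines both terms.

Comparing coefficients in $zz^{-1}=1$ now gives $a_jb_{j'}=a_{j'}b_j$ for all
such $j$ and $j'$. The vectors $(a_j,b_j)$ do not all lie on one line through
the origin, for otherwise $z$ would take at most two values. So two of them are
independent, and their indices have distance at most $2$ modulo $s$. The index
of every other nonzero vector is within distance $2$ of one of these two. Hence
all these indices lie in $7$ consecutive classes modulo $s$. After replacing
$\xi$ by a suitable power $\xi^{2^i}$, both $z$ and $z^{-1}$ are Laurent
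polynomials with exponents between $-64$ and $64$. Since $|U_s|>256$, their
product is $1$ as a Laurent polynomial. So $z$ is a monomial, and it is not
constant.
\end{proof}

\begin{lemma}\label{l:cubes}
Let $1\leq j\leq4$ and $u_1,\ldots,u_j\in K^*$. If $\sum u_i=\sum u_i^{-1}=0$,
then two of the $u_i$ have the same cube.
\end{lemma}

\begin{proof}
The case $j=1$ does not occur. For $j=2,3,4$ the polynomial $\prod(X+u_i)$ has
the form $X^2+c$, $X^3+c$ and $X^4+bX^2+c$, respectively. The first and the last
are squares.
\end{proof}

\begin{lemma}\label{l:five}
Let $F$ be a subfield of $\ff_{q^2}$, let $W\subseteq\ff_{q^2}$ be an
$F$-subspace and let $b\in\ff_{q^2}$. If $q\geq2^{10}|F|^4|W|$, then $b$ is a
sum of five elements of $U_m$, of which the first four are $F$-independent
modulo $W$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:weil}, the sum over $U_m$ of a nontrivial additive character of
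$\ff_{q^2}$ has absolute value at most $2\sqrt q+2$. By Parseval's identity, the
number of $5$-tuples with sum $b$ is at least
\[
(q+1)^5/q^2-(q+1)(2\sqrt q+2)^3\geq q^3/2 .
\]
Let $T_j$ be the largest number of solutions in $U_m^j$ of an equation
$\lambda_1u_1+\cdots+\lambda_ju_j=c$ with nonzero $\lambda_i\in\ff_{q^2}$. For
$j=2$ and $c\neq0$, taking norms gives a quadratic equation for $u_1$, so there
are at most two solutions. It follows that
\[
T_1\leq1,\qquad T_2\leq q+1,\qquad T_3\leq3(q+1),\qquad T_4\leq3(q+1)^2 .
\]
There are fewer than $|F|^4|W|$ nontrivial relations
$\sum_{i\leq4}\lambda_iu_i=c$ with $\lambda_i\in F$ and $c\in W$. A relation
with $j$ nonzero coefficients holds for at most $T_jT_{5-j}\leq3(q+1)^2$ of our
tuples. So some tuple satisfies none of them.
\end{proof}

\begin{lemma}\label{l:eleven}
It is NP-hard to decide whether a system of equations $a+b+c\equiv0\pmod{11}$,
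where $a,b,c$ are unknowns and not necessarily different, has a solution in the
set of squares $\{1,3,4,5,9\}$.
\end{lemma}

\begin{proof}
We reduce from the problem used for Theorem \ref{t:gap}. Take unknowns $o,o'$
with $o+o+o'\equiv0$, so that $o'\equiv9o$. An equation $a+o+c\equiv0$ with a
new unknown $c$ says that $a/o\in\{1,5,9\}$. The same equation with $o'$ says
that $a/o\in\{1,4,9\}$. Impose both for each Boolean variable $a$. Then
$a\in\{o,9o\}$, and three such values add up to zero if and only if exactly one
of them is $9o$.
\end{proof}

\begin{cons}
Let a system as in Lemma \ref{l:eleven} be given. A \emph{body} of type $1$, $2$
or $3$ is a set of positions labelled by $U_{15}$, $U_{11}$ or $U_{13}$,
respectively. Let $\zeta\in U_{15}$ have order $11$, and let $\eta_2$ and
$\eta_3$ generate $U_{11}$ and $U_{13}$. Their orders $2049$ and $8193$ are
prime to $11$.

For each equation we make a \emph{ring} of nine bodies in cyclic order, of types
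$1,2,3,1,2,3,1,2,3$. To these we attach the elements
\[
\theta=\zeta,\ \eta_2,\ \eta_3,\ \zeta,\ \eta_2,\ \eta_3,\
\zeta,\ \eta_2^{-2},\ \eta_3^{-2}.
\]
For each $\omega\in\ff_4^*$, the position $\omega\theta$ of a body is identified
with the position $\omega$ of the next body. The three bodies of type $1$ stand
for the three terms of the equation.

For each two consecutive occurrences of an unknown we make a \emph{link}. It
consists of the two bodies of these occurrences and five new bodies of type $1$.

Let $C^+$ be the binary code spanned by the following words.
\begin{itemize}
\item \emph{Body words}: the subsets of a body whose labels add up to zero.
\item \emph{Link words}: for each link and each $\xi\in U_{15}$, the seven
positions of the link with label $\xi$.
\end{itemize}
Let $C$ be the even weight subcode of $C^+$.
\end{cons}

\begin{proof}[Proof of Theorem \ref{t:exact}]
The problem is in NP, with certificate $(\bx,g)$. Let $C$ be as above, of length
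$n_0$. Let $m$ be the least odd multiple of $2145=15\cdot11\cdot13$ that exceeds
a sufficiently large constant times $n_0$. Append zero coordinates to $C$ until
the redundancy is $2m$. We show that the resulting code has the form
\eqref{e:circle} if and only if the system is solvable.

Suppose that it has this form. By Lemma \ref{l:rigid}, on each body we have
$z=u\xi^{2^j}$. Call $j$ the twist of the body. The sum of two link words lies
in $C$. So for the seven bodies of a link, the functions
$\sum_iu_i\xi^{2^{j_i}}$ and $\sum_iu_i^{-1}\xi^{-2^{j_i}}$ are constant.
Distinct characters are independent, so $\sum u_i=\sum u_i^{-1}=0$ within each
class of bodies with the same twist. No two $u_i$ have the same cube, since
otherwise two disjoint bodies would have the same image. By Lemma \ref{l:cubes}
each class has at least five members, so there is only one class. Hence each
unknown has a well-defined twist $j$. Give it the value $(-2)^j$, which is a
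square modulo $11$.

Consecutive bodies of a ring share three positions. So
$\omega^{2^j}=\omega^{2^{j'}}$ for their twists $j,j'$ and all
$\omega\in\ff_4^*$. Hence all twists in a ring have the same parity. Going once
around the ring gives $\prod\theta^{2^j}=1$. Taking the component of order $11$,
the twists of the three bodies of type $1$ satisfy
$2^{j_0}+2^{j_1}+2^{j_2}\equiv0\pmod{11}$. So the values solve the system.

Conversely, suppose that a solution is given. Write the value of each unknown as
$2^j$ modulo $11$, with $j$ even. Put $F_1=\ff_{4^{15}}$, $F_2=\ff_{4^{11}}$,
$F_3=\ff_{4^{13}}$ and
\[
F=\ff_{4^{2145}}=F_1\otimes_{\ff_4}F_2\otimes_{\ff_4}F_3\subseteq\ff_{q^2}.
\]

We first place one ring in $F\cap U_m$. Let $j_0,j_1,j_2$ belong to its three
terms, and read indices modulo $3$. Put $\alpha_0=1$ and
$\alpha_{i+1}=\alpha_i\zeta^{2^{j_i}}$. This is consistent because the equation
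holds. Put $\alpha_i'=\eta_2^i$ and $\alpha_i''=\eta_3^i$ for $i=0,1,2$. Map the
$i$-th bodies of types $1$, $2$ and $3$ by
\[
\xi\mapsto\alpha_i\alpha_i'\alpha_i''\,\xi^{2^{j_i}},\qquad
\xi\mapsto\alpha_{i+1}\alpha_i'\alpha_i''\,\xi,\qquad
\xi\mapsto\alpha_{i+1}\alpha_{i+1}'\alpha_i''\,\xi .
\]
These maps agree on the shared positions.

Each of the triples $\alpha,\alpha',\alpha''$ is independent over $\ff_4$. For
$\alpha'$ and $\alpha''$ this is clear. A relation among the $\alpha_i$ would be
a vanishing sum of at most three elements of $U_{15}$ with different cubes.
Together with its $2^{15}$-th power it would contradict Lemma \ref{l:cubes}.
Extend the triples to bases of $F_1,F_2,F_3$ and use the product basis of $F$.
The bodies span the coordinate subspaces
\[
F_1\alpha_i'\alpha_i'',\qquad \alpha_{i+1}F_2\alpha_i'',\qquad
\alpha_{i+1}\alpha_{i+1}'F_3 .
\]
Consecutive ones have exactly one basis vector in common, and its multiples by
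$\ff_4^*$ are the images of the shared positions. No other two have a basis
vector in common. In particular the ring is mapped injectively.

Take a subset of the ring whose image adds up to zero, and split it into nine
parts, one in each body. The sum of a part involves only the two shared basis
vectors of its body, and neighbouring parts have the same coefficient at their
common one. Adding a suitable shared position to both parts makes this
coefficient zero. So the subset is a sum of body words.

We now place all bodies. Multiply each ring $\gamma$ by an element
$u_\gamma\in U_m$, such that $1$ and the $u_\gamma$ are independent over $F$.
Then treat the links one at a time. The two old bodies of a link are mapped by
$u_1\xi^{2^j}$ and $u_2\xi^{2^j}$. Let $W$ be the $F$-span of $1$ and of all
points placed so far. By Lemma \ref{l:five} there are $u_3,\ldots,u_7\in U_m$
with sum $u_1+u_2$, such that $u_3,\ldots,u_6$ are independent modulo $W$. Map
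the new bodies by $u_i\xi^{2^j}$. All these choices are possible, since
$|W|\leq|F|^{n_0+1}$ and $m/n_0$ is large. The points $z_i$ so obtained are
distinct, their span does not contain $1$, and $\sum c_iz_i=0$ for all
$\bc\in C^+$.

Let $\bc$ be any word with $\sum c_iz_i=0$. Its part in a new body adds up to
$\mu_iu_i$ with $\mu_i\in F_1$. By the independence, the five $\mu_i$ of a link
are equal. As $U_{15}$ spans $F_1$, adding link words makes them all zero. The
part in each new body is then a body word. The part in each ring adds up to
zero, because the $u_\gamma$ are independent. So $\bc\in C^+$.

Since $1$ is not in the span of the $z_i$, it follows that
$\sum c_i(z_i+1)=0$ if and only if $\bc\in C$. Finally, the elements $z+1$ with
$z\in U_m$ span $\ff_{q^2}$ by Lemma \ref{l:weil}. For the appended coordinates
choose points $z$ such that the elements $z+1$ form a basis modulo the span of
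the $z_i+1$. Then the padded code has the form \eqref{e:circle}.
\end{proof}

\section{Conclusion}

An error-correcting pair is easy to find for an MDS code of distance $2t+1$.
For general codes it is hard to detect, in the worst case and, if random codes
are hard to decode, also on average. In particular, a Goppa decoder can serve as
a trapdoor with no assumption beyond the hardness of decoding.

These results have limits. Corollary \ref{c:main} is asymptotic. It needs many
random parity checks and $t<n^{1/4}$, so it says nothing about the keys of
Classic McEliece and does not conflict with \cite{GIJS}. In Theorem
\ref{t:exact} the degree is two and the extension degree $m$ is large. We do not
know whether the factor $t^2$ in Corollary \ref{c:main} can be lowered, or
whether Theorem \ref{t:exact} holds with $m=O(\log n)$ and growing $t$. The
question of \cite{MP15} about curves of positive genus is not addressed here.

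\begin{thebibliography}{99}

\bibitem{Al} M. Alekhnovich. More on average case vs approximation complexity.
FOCS 2003.

\bibitem{AIK} B. Applebaum, Y. Ishai and E. Kushilevitz. Cryptography with
constant input locality. \emph{J. Cryptology} 22, 2009.

\bibitem{BL} T. Berger and P. Loidreau. How to mask the structure of codes for a
cryptographic use. \emph{Des. Codes Cryptogr.} 35, 2005.

\bibitem{CS} R. Canto Torres and N. Sendrier. Analysis of information set
decoding for a sub-linear error weight. PQCrypto 2016.

\bibitem{CFS} N. Courtois, M. Finiasz and N. Sendrier. How to achieve a
McEliece-based digital signature scheme. ASIACRYPT 2001.

\bibitem{FGOPT} J.-C. Faug\`ere, V. Gauthier-Uma\~na, A. Otmani, L. Perret and
J.-P. Tillich. A distinguisher for high-rate McEliece cryptosystems. \emph{IEEE
Trans. Inform. Theory} 59, 2013.

\bibitem{FS} J.-B. Fischer and J. Stern. An efficient pseudo-random generator
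provably as secure as syndrome decoding. EUROCRYPT 1996.

\bibitem{GIJS} A. Ghoshal, Y. Ishai, A. Jain and N. Sun. Quasipolynomial
cryptanalysis of the McEliece cryptosystem (or: PIR meets McEliece). Cryptology
ePrint Archive 2026/1630.

\bibitem{GL} O. Goldreich and L. Levin. A hard-core predicate for all one-way
functions. STOC 1989.

\bibitem{HW} T. Hemmert and A. Wiemers. Distinguishing Goppa codes using
higher-order vanishing. CRYPTO 2026.

\bibitem{KMP} E. Kiltz, D. Masny and K. Pietrzak. Simple chosen-ciphertext
security from low-noise LPN. PKC 2014.

\bibitem{Ko} R. K\"otter. A unified description of an error locating procedure
for linear codes. Algebraic and Combinatorial Coding Theory, Voneshta Voda,
1992.

\bibitem{LW} N. Littlestone and M. Warmuth. Relating data compression and
learnability. Manuscript, 1986.

\bibitem{MS} F. J. MacWilliams and N. J. A. Sloane. \emph{The Theory of
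Error-Correcting Codes}. North-Holland, 1977.

\bibitem{MP12} I. M\'arquez-Corbella and R. Pellikaan. Error-correcting pairs
for a public-key cryptosystem. arXiv:1205.3647, 2012.

\bibitem{MP15} I. M\'arquez-Corbella and R. Pellikaan. A characterization of MDS
codes that have an error correcting pair. arXiv preprint, August 2015.

\bibitem{Mc} R. J. McEliece. A public-key cryptosystem based on algebraic coding
theory. DSN Progress Report 42--44, 1978.

\bibitem{MM} C. J. Moreno and O. Moreno. Exponential sums and Goppa codes I.
\emph{Proc. Amer. Math. Soc.} 111, 1991.

\bibitem{Ni} H. Niederreiter. Knapsack-type cryptosystems and algebraic coding
theory. \emph{Problems Control Inform. Theory} 15, 1986.

\bibitem{Pe} R. Pellikaan. On decoding by error location and dependent sets of
error positions. \emph{Discrete Math.} 106/107, 1992.

\bibitem{Ra} H. Randriambololona. The syzygy distinguisher. EUROCRYPT 2025.

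\bibitem{Sa} J. B. Saxe. Embeddability of weighted graphs in $k$-space is
strongly NP-hard. Allerton Conference, 1979.

\bibitem{Sc} T. J. Schaefer. The complexity of satisfiability problems. STOC
1978.

\bibitem{Sh} V. Shoup. New algorithms for finding irreducible polynomials over
finite fields. \emph{Math. Comp.} 54, 1990.

\bibitem{SS} V. M. Sidelnikov and S. O. Shestakov. On insecurity of
cryptosystems based on generalized Reed-Solomon codes. \emph{Discrete Math.
Appl.} 2, 1992.

\bibitem{Wi06} C. Wieschebrink. Two NP-complete problems in coding theory with
an application in code based cryptography. ISIT 2006.

\bibitem{Wi10} C. Wieschebrink. Cryptanalysis of the Niederreiter public key
scheme based on GRS subcodes. PQCrypto 2010.

\end{thebibliography}
\end{document}
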